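# Shock profiles of arbitrary strength for the relativistic Boltzmann equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the relativistic Boltzmann equation has positive continuous shock profiles of every strength, for hard balls and for every continuous cross-section lying between two positive constants.

## 1. Introduction

We study the steady relativistic Boltzmann equation in one space variable,
$$v_1\partial_xf=Q(f,f):=\int_{\mathbb R^3}\int_{S^2}w\,\sigma(g,\vartheta)\,\{f(p')f(q')-f(p)f(q)\}\,d\omega\,dq. \tag{1.1}$$
Here $f(x,p)\ge0$ is the density of particles with position $x\in\mathbb R$, momentum $p\in\mathbb R^3$ and velocity $v$. The factor $w$ is the Møller velocity and $\sigma$ is the cross-section. The particle mass and the speed of light equal $1$. Let $M_-$ and $M_+$ be two Jüttner equilibria with the same fluxes of particles, energy and momentum, and let $M_-$ be supersonic. We look for a *shock profile*, that is, a solution with
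$$\lim_{x\to-\infty}f(x,\cdot)=M_-,\qquad \lim_{x\to+\infty}f(x,\cdot)=M_+. \tag{1.2}$$

The existence of kinetic profiles of large amplitude is called the structure problem. Pogan and Zumbrun [22] count it among the fundamental open problems of the theory. The published constructions for the Newtonian Boltzmann and Landau equations [8, 19, 20, 1, 27, 12] give weak shocks only, while strong shocks have been obtained for simplified models such as that of [14]. The question has a further interest in relativity, because causal fluid models can fail to have a continuous profile for a strong shock [21, 13], whereas kinetic simulations display one [6]. Steady solutions of (1.1) have been constructed by contraction in a slab [16] and near equilibrium in a half-space [26]. We know of no existence theorem for (1.1)(1.2), even for weak shocks. We solve this problem with no restriction on the strength of the shock or on the temperature.

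The method comes from the work of Secchi and Stuart [24] on Hamiltonian systems. They use a topological degree to obtain solutions far from a trivial one. They recover compactness on the real line by passing to limits of translates, provided that the limit equations have no homoclinic orbits. For (1.1), homoclinic orbits are forbidden by the H-theorem. In place of their Fredholm degree we use the Leray–Schauder degree on long slabs, as was done for flames in [4].

The main step is an a priori bound independent of the length of the slab, given in Theorem 4.7. There are two difficulties. First, energetic particles moving parallel to the shock front are not seen by the conserved fluxes, and in relativistic kinematics their collision products keep nearly the same direction. Lemmas 4.2 and 4.3 control them with singular weights. Second, the gas might collect in a thin, cold and very dense layer. Lemmas 4.5 and 4.6 exclude this. The existence result is Theorem 5.3, exponential convergence to $M_\pm$ is Theorem 5.4, and Section 6 illustrates them.

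Several tools are borrowed. Measuring length by mass and exploiting the entropy production in a slab are ideas found in Arkeryd and Nouri [3], and entropy inequalities in a half-space appear in [5]. Moment estimates go back to Povzner; see [25] for the relativistic case. Surface representations of the gain term, and the pointwise bounds they give, are due to Carleman [9]; see [15] for the relativistic case. Compactness of the gain term is due to Lions [18] and Andréasson [2].

**Notation**

- $p^0=\sqrt{1+|p|^2}$, $v=p/p^0$, $K=p^0-1$, $\zeta=|p_1|/|p|$ and $W_k=(p^0)^{-k}$. A star, a prime, or both, indicate evaluation at $q$, $p'$ or $q'$ respectively.
- $\langle p,q\rangle=p^0q^0-p\cdot q$, $g^2=2\langle p,q\rangle-2$, $s=g^2+4$ and $w=g\sqrt s/(2p^0q^0)$.
- $p',q'$ are the momenta equal to $\pm g\omega/2$ in the centre-of-momentum frame of $p,q$. The scattering angle in that frame is $\vartheta$, and $d\omega$ is the uniform probability on $S^2$.
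- $n(f)=\int f\,dp$, and $J(f)=(j,E,P)=\int v_1(1,p^0,p_1)f\,dp$ is the flux of $f$.
- *Axisymmetric* means invariant under rotations about the $p_1$-axis.

## 2. A review of continuation by topological degree

Let $X$ be a real Banach space. If $\Phi(t,\cdot)$ has relatively compact range, then $I-\Phi(t,\cdot)$ has degree one on a large ball. This has the following classical consequence [17, 7].

**Theorem 2.1.** *Let $\Phi:[0,2]\times X\to X$ be continuous with relatively compact range. Then $\{(t,x):x=\Phi(t,x)\}$ contains a connected set meeting both $\{0\}\times X$ and $\{2\}\times X$.*

Our estimates will hold only for some of the fixed points, so we need a localized form.

**Theorem 2.2.** *Let $\mathcal C\subset X$ be closed and convex. Let $\mathcal T:[0,2]\times\mathcal C\to X$ be continuous with relatively compact range, and let $\Gamma:\mathcal C\to\mathbb R$ be continuous. Set $\Sigma=\{(t,x):x=\mathcal T(t,x),\ \Gamma(x)\le\delta\}$ and suppose that*

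(i) *$\mathcal T(0,\cdot)$ is a constant $x_0\in\mathcal C$ with $\Gamma(x_0)<\delta$;*

(ii) *every point of $\Sigma$ has a neighbourhood in $[0,2]\times\mathcal C$ which $\mathcal T$ maps into $\mathcal C$;*

(iii) *$\Sigma$ has no point with $t=2$.*

*Then $\Gamma=\delta$ at some point of $\Sigma$.*

*Proof.* By Dugundji's theorem there is a retraction $r$ of $X$ onto $\mathcal C$. Let $S$ be the connected set given by Theorem 2.1 for $\Phi(t,x)=r\mathcal T(t,rx)$. The set $S\cap\Sigma$ is closed in $S$ and contains $(0,x_0)$. If $\Gamma<\delta$ on $\Sigma$, it is also open in $S$, since $r\mathcal T=\mathcal T$ near $\Sigma$ by (ii). Then $S\subset\Sigma$, contrary to (iii). ∎

## 3. The functional setting

The *equilibrium* with density $\rho>0$, temperature $T>0$ and velocity $U\in(-1,1)$ is
$$\rho\Big(\int e^{-q^0/T}dq\Big)^{-1}\exp\Big(-\frac{p^0-Up_1}{T\sqrt{1-U^2}}\Big).$$
Its enthalpy, specific heat and sound speed are given by
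$$h(T)=T+\frac{\int p^0e^{-p^0/T}dp}{\int e^{-p^0/T}dp},\qquad c_p=h'(T),\qquad c_s^2=\frac{Tc_p}{h\,(c_p-1)}.$$
We make two hypotheses.

**(H1)** $\sigma$ is continuous and $0<\inf\sigma\le\sup\sigma<\infty$.

**(H2)** $M=M_-$ is an equilibrium with $U>c_s$.

In (H2) the shock is at rest and the gas enters it normally from the left, as can be arranged by a Lorentz transformation. After rescaling $x$ and symmetrizing, we may suppose that $1\le\sigma\le\sigma_1$ and $\sigma(g,\vartheta)=\sigma(g,\pi-\vartheta)$.

We use two standard facts [10, 11]. The measure $w\sigma\,d\omega\,dp\,dq$ is invariant under the exchange of the two particles and under the exchange of $(p,q)$ with $(p',q')$. The continuous functions with $\psi'+\psi'_*=\psi+\psi_*$ are the linear combinations of $1,p^0,p_1,p_2,p_3$.

The next lemma collects what we need about the jump conditions; compare [23]. A direct proof is given in Section 7.

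**Lemma 3.1.** (1) *At most two equilibria have a given flux with $j>0$. Exactly one equilibrium $M_+\ne M$ has $J(M_+)=J(M)$, and it satisfies $0<U_+<c_s(T_+)$.*

(2) *The flux of $M$ satisfies $E>\sqrt{P^2+j^2}$.*

(3) *For an equilibrium $\widetilde M$, the form $\int v_1\psi^2\widetilde M\,dp$ on $\operatorname{span}\{1,p^0,p_1\}$ is positive definite if $U>c_s$, and nondegenerate if $0<U<c_s$.*

**Lemma 3.2.** *Let $p\neq q$.*

(1) *$w$ is convex in $v_*$, and $\sqrt{1-|v|^2}\,|v-v_*|\le w\le|v-v_*|$. Also $s\le4p^0q^0$, so that $w\le g/\sqrt{p^0q^0}\le g$.*

(2) *$K'\le K+K_*$ and $|v'|^2\le|v|^2+|v_*|^2$.*

(3) *Under $d\omega$, $K'$ is uniformly distributed on a concentric subinterval of $[0,K+K_*]$ containing $K$ and $K_*$. Likewise $p_1'$ is uniformly distributed on an interval of length at least $g$ containing $p_1$.*

*Proof.* With $z=v_*-v$ we have $w^2=|z|^2-|v\times z|^2$, a positive quadratic form in $z$. Together with $1+|p||q|\le p^0q^0$ this gives (1). Part (2) follows from conservation of energy, since $|v|^2=1-(1+K)^{-2}$ is increasing and concave in $K$ and vanishes at $0$.

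As four-vectors, $p'=\frac12(p+q)+\frac g2\Lambda(0,\omega)$ for a Lorentz matrix $\Lambda$. An affine function of $\omega$ is uniformly distributed on its range, and $\sum_{i=1}^3\Lambda_{1i}^2=1+\Lambda_{10}^2\ge1$. This gives (3). ∎

It follows that, for $0<\alpha<1$,
$$\int|p_1'|^{-\alpha}d\omega\le C_\alpha\max(|p_1|,g)^{-\alpha},\qquad \int K'^{\,2k}d\omega\le\frac{(K+K_*)^{2k}}{2k+1}\quad(k\ge1), \tag{3.1}$$
and that
$$\text{the law of }p_1'\text{ under }w\,d\omega\text{ has density at most }1. \tag{3.2}$$

The gain term $Q^+(f_1,f_2)=\iint w\sigma f_1(p')f_2(q')\,d\omega\,dq$ is symmetric, and
$$\int Q^+(f_1,f_2)\varphi\,dp=\iiint w\sigma f_1(p)f_2(q)\varphi(p')\,d\omega\,dp\,dq.$$
The following properties are proved in Section 7. All functions in the statement are dominated by a multiple of $W_8$.

**Theorem 3.3.** (1) *$Q^+(f_1,f_2)$ is continuous. If both arguments converge weakly in $L^2$ under a common bound $CW_8$, then $Q^+$ converges locally uniformly.*

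(2) *If $f\ge0$ and $\int(p^0)^4f\le B$, then $\|Q^+(f,f)\|_\infty\le\varepsilon\|f\|_\infty+C(\varepsilon,B)$ for every $\varepsilon>0$.*

(3) *If $l\ge8$ and $0\le f\le BW_{l+3}$, then*
$$Q^+(f,W_l)\le\Big(\frac{6\sigma_1n(f)}{l-2}+\frac{C_lB}{p^0}\Big)W_l.$$

(4) *Let $8\le l\le k$ and $\Phi=AW_k+A'W_l$ with $A,A'\ge0$. If $0\le f\le\min(\Phi,B)$ and $\int(p^0)^2f\le B$, then*
$$Q^+(f,f)\le\Big(\frac{12\sigma_1n(f)}{l-2}+\frac{C_kB}{(p^0)^{1/3}}\Big)\Phi.$$

To an axisymmetric $f\ge0$ with $n=n(f)>0$ we associate
$$u=\frac jn,\qquad\theta=\frac1n\int|v-ue_1|f\,dp,\qquad\nu=\frac1n\iint w\sigma f_*\,d\omega\,dq,\qquad G=\frac{Q^+(f,f)}{n\nu}.$$
Thus $ue_1$ is the mean velocity and $\theta\le2$ measures the spread of the velocities. We also set
$$d(f)=|J(f)-J(M)|+|n(f)-n(M)|,\qquad H(f)=\int v_1\Big(f\log\frac fM-f+M\Big)dp.$$
We fix $\delta\in(0,d(M_+))$ so small that, for some positive constants $c$ and $C$,
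$$|J-J(M)|\le2\delta\ \Longrightarrow\ j\ge c,\quad P\le C,\quad E\ge\sqrt{P^2+j^2}+c, \tag{3.3}$$
and
$$H(\widetilde M)>0\quad\text{for every equilibrium }\widetilde M\ne M\text{ with }d(\widetilde M)\le\delta. \tag{3.4}$$
Lemma 3.1(2) allows (3.3). For (3.4), note that $n,j,E$ determine the parameters of an equilibrium continuously, by (7.1) below. Moreover $H(Me^\psi)=\frac12\int v_1\psi^2M+O(|\psi|^3)$ for small $\psi\in\operatorname{span}\{1,p^0,p_1\}$, so Lemma 3.1(3) applies.

**Lemma 3.4.** *If $|u|\le u_0<1$, there are positive constants $c,\nu_0,R_0$, depending only on $u_0$, such that*
$$c\,(|v-ue_1|+\theta)\le\nu\le2\sigma_1,\qquad \nu\ge\nu_0\ \text{ for }p^0\ge R_0.$$
*In particular, $\nu\ge c|v|$ if $\zeta\le\frac12$ or $p^0\ge R_0$. One value of $u_0$ serves for all $f$ with $|J(f)-J(M)|\le2\delta$.*

*Proof.* Jensen's inequality and Lemma 3.2(1) give $\nu\ge\sqrt{1-u^2}\,|v-ue_1|$. This is bounded below when $|v|\ge(1+u_0)/2$. For smaller $|v|$ we have $\nu\ge\frac cn\int|v-v_*|f_*\ge c\theta/2$. These facts give the stated bounds.

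Finally $v_1p_1\ge v_1^2/\sqrt{1-v_1^2}$, and the right side is convex in $v_1$. Hence $u/\sqrt{1-u^2}\le P/j$, which is bounded by (3.3). ∎

From now on $\nu_0$ and $R_0$ refer to this value of $u_0$. We fix $N$ with
$$\frac{12\sigma_1}{N-2}\le\frac{\nu_0}4,\qquad N\ge k_0+4, \tag{3.5}$$
where $k_0\ge9$ depends only on $\sigma_1$ and is chosen in Lemma 4.2.

The substitution $dy=n\,dx$ turns (1.1) into the case $\lambda=1$ of
$$v_1\partial_yf=\frac\lambda nQ(f,f)=\lambda\nu(G-f). \tag{3.6}$$

**Definition 3.5.** A *solution* of (3.6) on an interval is an axisymmetric $f\ge0$ with $\sup f/W_N<\infty$ and $\inf_yn>0$, which is $C^1$ in $y$ and satisfies (3.6) whenever $p_1\ne0$. We put $f=G$ on $p_1=0$. Unless stated otherwise, $\lambda=1$.

The flux $J$ of a solution is independent of $y$. We write $H(y)=H(f(y))$ and
$$D(y)=\frac1{4n}\iiint w\sigma\,(f'f'_*-ff_*)\log\frac{f'f'_*}{ff_*}\,d\omega\,dp\,dq\in[0,\infty].$$
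The H-theorem holds in the following form, which is justified in Section 7.

**Lemma 3.6.** *Every solution satisfies $H(a)-H(b)\ge\lambda\int_a^bD\,dy$ for $a<b$. In particular, a solution with constant $H$ is independent of $y$.*

## 4. Admissible solutions

Fix $\gamma_0>1$ such that
$$\gamma_0\int_{p_1<0}v_1p_1M\,dp>P(M)+\delta. \tag{4.1}$$
For $L\ge1$ and $\gamma\in[1,\gamma_0]$ we impose
$$f(0,p)=M(p)\ \text{ for }p_1>0,\qquad f(L,p)=\gamma M(p)\ \text{ for }p_1<0. \tag{4.2}$$

**Definition 4.1.** A solution on $[0,L]$ is *admissible* if it satisfies (4.2) and $|J(f)-J(M)|\le\delta$.

In Lemmas 4.2 to 4.6, $f$ is admissible. The constants $c,C$ depend on $M$ and $\sigma$, but not on $f$, $L$ or $\gamma$. Note that $n\ge j\ge c$. Integrating (3.6) along characteristics gives, for $p_1\neq0$,
$$f(y,p)\le\gamma_0M+\int_0^L\frac1{|v_1|}\exp\Big(-\frac1{|v_1|}\Big|\int_{y'}^y\nu\Big|\Big)\frac{Q^+(f,f)}n(y',p)\,dy', \tag{4.3}$$
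and also
$$f(y,p)\le\max\{\gamma_0M(p),\ \sup\nolimits_{y'}G(y',p)\}. \tag{4.4}$$

**Lemma 4.2.** *The function $Y(y)=\int_{p^0\ge2}(p^0)^8f\,dp$ satisfies $\int_IY\,dy\le C$ on every interval $I$ of length at most $1$.*

*Proof.* For $k\ge9$ set
$$\varphi=K^k|p_1|^{-1/4},\qquad\Psi=|v|K^k|p|^{-1/4}.$$
Then $|v_1|\varphi\le\Psi=\zeta^{1/4}|v|\varphi$. By (3.1) and the Cauchy–Schwarz inequality,
$$\int\varphi(p')\,d\omega\le C_0k^{-1/2}(K+K_*)^k\max(|p_1|,g)^{-1/4}$$
with an absolute constant $C_0$. We use this to estimate $\frac1n\int Q^+(f,f)\varphi$. By symmetry we may restrict to pairs with $K_*\le K$, at the cost of a factor $2$.

If $K_*\le K/k$, then $(K+K_*)^k\le3K^k$. Such pairs contribute at most $6\sigma_1C_0k^{-1/2}\int\nu\varphi f$. We fix $k=k_0$ so that this is at most $\frac12\int\nu\varphi f$.

If $K/k\le K_*\le K$, then Lemma 3.2(1) gives
$$wg^{-1/4}\le(2|v|)^{3/4}(p^0q^0)^{-1/8}\le C|v||p|^{-1/4}.$$
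Hence $w\int\varphi(p')\,d\omega\le C\min(\Psi,\Psi_*)$. Let $\kappa\le\frac12$. The pairs with $\zeta\le\kappa$ or $\zeta_*\le\kappa$ contribute at most
$$C\int_{\zeta\le\kappa}\Psi f\le C\kappa^{1/4}\int\nu\varphi f,$$
by Lemma 3.4. We fix $\kappa$ so that this is at most $\frac18\int\nu\varphi f$.

If $\zeta>\kappa$, then $K\le|v||p|\le\kappa^{-2}v_1p_1$. So the mass of $f_*$ on $\{\zeta_*>\kappa,\ K_*\ge K/k\}$ is at most $CP/K$, and the remaining pairs contribute at most $C\int_{\zeta>\kappa}K^{-1}\Psi f$. For $K$ above a fixed threshold, $CK^{-1}\Psi\le\frac18\nu\varphi$ because $\nu\ge\nu_0$. Below that threshold, $K^{-1}\Psi+\Psi\le Cv_1p_1$ on $\{\zeta>\kappa\}$. Altogether,
$$\frac1n\int Q^+(f,f)\varphi\le\frac34\int\nu\varphi f+C,\qquad\int\Psi f\le C\int\nu\varphi f+C.$$

Multiply (3.6) by $\chi\varphi$, where $\chi=e^{-\varepsilon|y-y_0|}$, and integrate. All terms are finite by (3.5). The outgoing boundary terms have a favourable sign, and the incoming ones are bounded by (4.2). We obtain
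$$\frac14\iint\chi\nu\varphi f\le\frac C\varepsilon+\varepsilon\iint\chi\Psi f.$$
For a small fixed $\varepsilon$ this gives $\iint\chi\Psi f\le C$, uniformly in $y_0$. Since $\Psi\ge c(p^0)^8$ for $p^0\ge2$, the lemma follows. ∎

**Lemma 4.3.** *$Z(y)=\int|v|^2(p^0)^4f\,dp\le C$ for all $y$.*

*Proof.* Take a new $\kappa\le\min(\frac12,1/R_0)$ and let $\mathcal G=\{\zeta\le\kappa\}\cup\{p^0\ge1/\kappa\}$. Outside $\mathcal G$ we have $|v|^2(p^0)^4\le C_\kappa v_1p_1$.

On $\mathcal G$ we have $\nu\ge c|v|$ and $\kappa p^0/\zeta\ge1$. With $t=|y-y'|$, the kernel of (4.3) multiplied by $|v|^2(p^0)^4$ is therefore at most
$$\frac{|v|(p^0)^4}\zeta e^{-ct/\zeta}\le C\frac{e^{-ct/2}}{\sqrt t}\,\frac{|v|(p^0)^4}{\sqrt\zeta}\le C\kappa^{1/4}\frac{e^{-ct/2}}{\sqrt t}\,|v|^{7/4}(p^0)^5|p_1|^{-3/4}.$$
By (3.1), the inequality $wg^{-3/4}\le w^{1/4}$ and Lemma 3.2(1),(2),
$$\frac1n\int|v|^{7/4}(p^0)^5|p_1|^{-3/4}Q^+(f,f)\le C\int|v|^2(p^0)^5f\le C\,(Z+Z^{3/4}Y^{1/4}).$$
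Let $\overline Z=\sup Z$, which is finite. Since $t^{-2/3}$ is locally integrable, Hölder's inequality on unit intervals and Lemma 4.2 give
$$\overline Z\le C_\kappa+C\kappa^{1/4}\big(\overline Z+\overline Z^{3/4}\big),$$
with $C$ independent of $\kappa$. It remains to choose $\kappa$ small. ∎

**Lemma 4.4.** *There is a constant $r\in(0,1)$ such that, for all $y$,*
$$n\theta\ge c,\qquad\frac1n\int|v|f\le C\theta,\qquad\int_{|v|\ge r}f\ge c.$$

*Proof.* Let $b$ be the momentum with velocity $ue_1$. It is bounded, by Lemma 3.4. Since $b_1P+j\le b^0\sqrt{P^2+j^2}$, (3.3) gives
$$c\le b^0E-b_1P-j=\int v_1(\langle p,b\rangle-1)f.$$
Now $0\le\langle p,b\rangle-1\le\langle p,b\rangle^2-1\le C(p^0)^2|v-ue_1|^2$. By the Cauchy–Schwarz inequality, $c\le CZ^{1/2}(n\theta)^{1/2}$. This is the first estimate. The second follows because $u=j/n\le C\theta$.

Finally, $K\le|v|^2p^0$ gives
$$c\le E-j=\int v_1Kf\le rZ+Z^{1/2}\Big(\int_{|v|\ge r}f\Big)^{1/2},$$
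and we take $r$ small. ∎

Thus fast particles are present everywhere. Where the rest of the gas is cold, they produce a large amount of entropy.

**Lemma 4.5.** *$\int_I\theta\,dy\ge e^{-C/|I|}$ for every interval $I\subset[0,L]$ with $0<|I|\le1$.*

*Proof.* By (4.2), $H(0)\le0$ and $H(L)\ge-C$. Hence $\int_0^LD\le C$.

Suppose that $\theta(y)\le\eta$, with $\eta$ small. By Lemma 4.4, at least half of the mass of $f(y)$ lies in $\{|v|\le a\}$, where $a=C\eta\le r/2$. Let $S=\{(p,q,\omega):|v|\ge r,\ |v_*|\le a\}$ and set
$$m=\frac1n\int_Sw\sigma ff_*,\qquad m'=\frac1n\int_Sw\sigma f'f'_*.$$
On $S$ we have $w\ge r/4$, so $m\ge c$.

To estimate $m'$, exchange $(p,q)$ and $(p',q')$. The condition $|v'|\ge r$ implies $|v|^2+|v_*|^2\ge r^2$, and $|v_*'|\le a$ implies $|q_1'|\le2a$. Since $q'_1$ has the same law as $p_1'$, (3.2) gives
$$m'\le\frac{4\sigma_1a}{nr^2}\iint(|v|^2+|v_*|^2)ff_*\le C\eta Z\le C\eta.$$
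The function $(m-m')\log(m/m')$ is jointly convex and homogeneous of degree one. Therefore
$$4D(y)\ge(m-m')\log(m/m')\ge c\log(1/\eta).$$
So the set $\{\theta\le\eta\}$ has measure at most $C/\log(1/\eta)$. For $\eta=e^{-C'/|I|}$ with $C'$ large, this is at most $|I|/2$. Then $\int_I\theta\ge\eta|I|/2$, which gives the claim. ∎

**Lemma 4.6.** *$n(y)\le C$ for all $y$.*

*Proof.* Let $\overline n=\sup n$ and $0<\varepsilon\le\frac12$. The particles with $|v|\ge\varepsilon$ have mass at most $Z/\varepsilon^2$. For the others, $\xi=|p_1|\le2\varepsilon$ and $\xi/2\le|v_1|\le\xi$.

A pair can produce $|p_1'|=\xi\le1$ only if $|v|+|v_*|\ge\xi/2$. Thus (3.2) and Lemma 4.4 give, for almost every $p_1$ in this range,
$$\frac1n\int Q^+(f,f)\,dp_2\,dp_3\le C\,\overline n\,\min(1,\theta/\xi).$$
We insert this and $\nu\ge c\theta$ in (4.3). It suffices to treat $y'=y-t<y$, since the other side is identical. Put $\tau(t)=\int_{y-t}^y\theta$. The contribution to $n(y)$ is at most $C\overline n\int_0^y\mathcal K(t)\,dt$, where, for any $0<\alpha\le1$,
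$$\mathcal K=\int_0^{2\varepsilon}e^{-c\tau/\xi}\min\Big(1,\frac{\tau'}\xi\Big)\frac{d\xi}\xi\le C_\alpha e^{-c\tau/(4\varepsilon)}\Big(\frac{\tau'}\tau\Big)^\alpha.$$

For small $t$ we take $\alpha=\frac13$. If $\ell\le\min(1,y)$, then Hölder's inequality and Lemma 4.5 give
$$\int_{\ell/2}^\ell\Big(\frac{\tau'}\tau\Big)^{1/3}dt\le\ell^{2/3}\Big(\log\frac{\tau(\ell)}{\tau(\ell/2)}\Big)^{1/3}\le C\ell^{1/3}.$$
Summing over dyadic intervals, $\int_0^{\min(\ell,y)}\mathcal K\le C\ell^{1/3}$ for every $\ell\le1$.

For $t\ge\ell$ we take $\alpha=1$. If $y>\ell$, this gives
$$\int_\ell^y\mathcal K\,dt\le C\int_{\tau(\ell)}^\infty e^{-c\tau/(4\varepsilon)}\frac{d\tau}\tau\le C\varepsilon e^{C/\ell}.$$
We conclude that $\overline n\le C\varepsilon^{-2}+C(\ell^{1/3}+\varepsilon e^{C/\ell})\,\overline n$. Choose first $\ell$ and then $\varepsilon$ small. ∎

**Theorem 4.7.** *There are positive constants $c_0,C$ and $A_k$, independent of $L$ and $\gamma$, such that every admissible solution satisfies*
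$$c_0\le n\le C,\qquad\nu\ge c_0,\qquad\max(f,G,\gamma_0M)\le A_kW_k\quad\text{for all }k\ge0. \tag{4.5}$$

*Proof.* Lemmas 4.4 and 4.6 give $\theta\ge c$, and so $\nu\ge c$. Also $\int(p^0)^4f\le C(n+Z)\le C$. By (4.4) and Theorem 3.3(2), $\sup f\le\frac12\sup f+C$. Hence $f$ and $G$ are bounded by a constant.

Let $k\ge N$, $\varepsilon>0$ and $\Phi=W_k+\varepsilon W_N$. The number $A=\sup f/\Phi$ is finite. By Theorem 3.3(4) and (3.5), there is $R_k$, independent of $\varepsilon$ and $A$, such that $G\le\frac12A\Phi$ for $p^0\ge R_k$. For $p^0\le R_k$ we have $G\le C\le C_k\Phi$. Thus (4.4) gives $A\le\max(C_k,A/2)$. Now let $\varepsilon\to0$. ∎

**Theorem 4.8.** *For every $L\ge1$ there is an admissible solution with $\max_{0\le y\le L/2}d(f(y))=\delta$.*

*Proof.* Let $A=2A_N$, and let $\mathcal B$ be the set of axisymmetric functions of $p$ with $0\le f\le AW_N$ and $n(f)\ge c_0/2$. It is convex and compact in $H^{-1}(\mathbb R^3)$, and convergence in $\mathcal B$ is weak convergence in $L^2$. By compactness, $|u|$ stays away from $1$ and $\theta$ stays away from $0$ on $\mathcal B$. Lemma 3.4 and Theorem 3.3(4) then give $\nu\ge c$ and $G\le CW_N$ on $\mathcal B$. By Theorem 3.3(1), $\nu$ and $G$ are continuous on $\mathcal B\times\mathbb R^3$.

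We apply Theorem 2.2 with
$$X=C([0,L],H^{-1}),\qquad\mathcal C=C([0,L],\mathcal B),\qquad\Gamma(f)=\max_{0\le y\le L/2}d(f(y)).$$
For $t\in[0,2]$ put $\lambda=\min(t,1)$ and $\gamma=1+(\gamma_0-1)(t-1)_+$. Let $\mathcal T(t,f)$ be the solution $F$ of the linear equation
$$v_1\partial_yF=\lambda\nu_f(G_f-F)$$
with boundary values (4.2). It is bounded by the right side of (4.4). Hence $0\le F\le CW_N$ and $|\partial_yF|\le CW_N/|v_1|$. These bounds give equicontinuity in $y$ with values in $L^2$, so the range of $\mathcal T$ is relatively compact in $X$. Continuity of $\mathcal T$ follows from the explicit formula for $F$ and dominated convergence.

Condition (i) holds with $x_0=M$. A fixed point with $0<t\le1$ has $H(0)\le0\le H(L)$. By Lemma 3.6 it is independent of $y$, and so equals $M$. Thus every point of $\Sigma$ is an admissible solution. Evaluating $P$ at $y=L$, we see from (4.1) that (iii) holds.

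For (ii), let $(t_i,f_i)\to(t,f)\in\Sigma$. For large $i$ we have $|J(f_i(y))-J(M)|\le2\delta$ for all $y$. By Lemma 3.4, Theorem 3.3(4) and (3.5), there is $R$, independent of $i$, with $G_{f_i}\le AW_N$ for $p^0\ge R$. For $p^0\le R$, $G_{f_i}$ converges uniformly to $G_f\le\frac12AW_N$. Therefore $\mathcal T(t_i,f_i)\le AW_N$ for large $i$. The density of $\mathcal T(t_i,f_i)$ converges uniformly to $n(f(y))\ge c_0$, so $\mathcal T(t_i,f_i)\in\mathcal C$ for large $i$. ∎

## 5. Profiles on the whole line

As in [24], we now examine limits of translates.

**Lemma 5.1.** *Let $f_i$ be solutions on intervals $I_i$, all satisfying (4.5). Suppose that either*

(a) *the $I_i$ exhaust $\mathbb R$, or*

(b) *$I_i=[0,L_i]$, $L_i\to\infty$ and $f_i(0,p)=M(p)$ for $p_1>0$.*

*Then a subsequence converges, locally uniformly on $\{p_1\ne0\}$, to a solution $f$ on $\mathbb R$, respectively $[0,\infty)$, which satisfies (4.5). The quantities $n,J,H$ converge locally uniformly in $y$. In case (a) the convergence is locally uniform on $\mathbb R\times\mathbb R^3$, and $f$ is continuous and positive.*

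*Proof.* As in Theorem 4.8, a subsequence converges in $H^{-1}$, locally uniformly in $y$. Hence $\nu_i$ and $G_i$ converge locally uniformly. Every solution satisfies
$$f(y,p)=f(y-\tau v_1,p)e^{-a(\tau)}+\int_0^\tau(\nu G)(y-tv_1,p)\,e^{-a(t)}dt,\qquad a(t)=\int_0^t\nu(y-t'v_1,p)\,dt', \tag{5.1}$$
as long as $y-\tau v_1$ lies in its interval. This includes $p_1=0$. Take $\tau$ to be the exit time, or let it tend to infinity. Since $a(t)\ge c_0t$, dominated convergence gives all the assertions except positivity.

By (5.1), $f(y,p)>0$ whenever $G(y,p)>0$. By (7.3) below, this holds at each outcome of a collision between two momenta where $f(y,\cdot)>0$. In a suitable Lorentz frame, $f(y,\cdot)$ is positive on some ball $\{K<K_1\}$. Two perpendicular momenta with equal energies close enough to $K_1$ have outcomes filling an interval of energies around $K_1$. Rotating them, we obtain a larger ball. So there is no largest such ball, and $f>0$. ∎

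The next lemma contains the absence of homoclinic orbits.

**Lemma 5.2.** *Let $f$ be a solution on $[0,\infty)$ or $\mathbb R$ which satisfies (4.5) and has $j>0$. At each infinite end, $f(y)$ converges to an equilibrium with flux $J(f)$, in every norm $\sup_p(p^0)^k|\cdot|$. If $f$ is defined on $\mathbb R$ and the two limits coincide, then $f$ is independent of $y$.*

*Proof.* The function $H$ is bounded and monotone. By Lemma 5.1(a), every sequence of translates tending to one end has a subsequence converging to a positive continuous solution with constant $H$. By Lemma 3.6 this limit is independent of $y$ and has $D=0$. Its logarithm is then a collision invariant, so it is an equilibrium with flux $J(f)$.

There are at most two such equilibria, and the limit set of $f(y)$ in $H^{-1}$ is connected. Hence the limit is unique. Locally uniform convergence and (4.5) give convergence in the weighted norms. If the two limits coincide, $H$ is constant and Lemma 3.6 applies to $f$. ∎

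**Theorem 5.3.** *Suppose that (H1) and (H2) hold, and let $M_+$ be the other equilibrium with the same flux as $M_-$. Then there is a continuous axisymmetric function $f:\mathbb R\times\mathbb R^3\to(0,\infty)$, with $v_1f$ of class $C^1$ in $x$, which satisfies (1.1) at every point. For every $k\ge0$,*
$$\sup_{x,p}\,(p^0)^kf(x,p)<\infty,\qquad\lim_{x\to\pm\infty}\sup_p\,(p^0)^k|f(x,p)-M_\pm(p)|=0.$$

*Proof.* Take $L_i\to\infty$, and let $f_i$ be given by Theorem 4.8. Choose $y_i\le L_i/2$ with $d(f_i(y_i))=\delta$.

We first show that no boundary layer remains at $y=0$. By Lemma 5.1(b), a subsequence of $f_i$ converges to a solution $f^0$ on $[0,\infty)$ with $d(f^0(y))\le\delta$ for all $y$. By Lemma 5.2, $f^0$ tends to an equilibrium $\widetilde M$ with $d(\widetilde M)\le\delta$. The boundary condition, Lemma 3.6 and (3.4) give
$$0\ge H(f^0(0))\ge H(\widetilde M)\ge0.$$
Hence $\widetilde M=M$ and $H$ is constant, so $f^0\equiv M$. It follows that $J(f_i)\to J(M)$ and $y_i\to\infty$.

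Since also $L_i-y_i\to\infty$, a subsequence of $f_i(y_i+\cdot)$ converges to a positive continuous solution $f$ on $\mathbb R$. It satisfies (4.5) and
$$J(f)=J(M),\qquad d(f(0))=\delta,\qquad d(f(y))\le\delta\ \text{ for }y\le0.$$
By Lemmas 5.2 and 3.1, its two limits belong to $\{M_-,M_+\}$. The limit at $-\infty$ is $M_-$, because $d(M_+)>\delta$. If the limit at $+\infty$ were also $M_-$, Lemma 5.2 would give $f\equiv M_-$, contrary to $d(f(0))=\delta$. So that limit is $M_+$.

Finally, $x=\int_0^ydy'/n(y')$ is a $C^1$ diffeomorphism of $\mathbb R$ which transforms (3.6) into (1.1). ∎

The same use of translates, applied to the linearized equation, gives the rate of convergence.

**Theorem 5.4.** *For the profile of Theorem 5.3 there is $b>0$ such that, for every $k$,*
$$|f(x,p)-M_\pm(p)|\le C_ke^{-b|x|}(p^0)^{-k}\qquad\text{for }\pm x\ge0.$$

*Proof.* We treat $x\to+\infty$; the other end is identical. Write $\widetilde M=M_+$, $z=f-\widetilde M$ and $\mathcal Rz=\iint w\sigma z_*\,d\omega\,dq$. Then $J(z)=0$ and
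$$v_1\partial_xz+(\mathcal Rf)z=Q^+(f+\widetilde M,z)-\widetilde M\,\mathcal Rz. \tag{5.2}$$
By Theorem 3.3(3) and (3.5), there is $R$ such that, for $p^0\ge R$ and large $x$, the right side has modulus at most $\frac12(\mathcal Rf)W_N\sup_p|z|/W_N$.

Let $m(\xi)=\sup_{x\ge\xi}\sup_p|z|/W_N$. We claim that, for some $\ell$, $m(\xi+\ell)\le\frac34m(\xi)$ for all large $\xi$. This proves the theorem for $k=N$. Taking the geometric mean with the bound $|z|\le C_kW_{2k}$ then proves it for all $k$.

If the claim fails, there are $\xi_i\to\infty$, $x_i\ge\xi_i+i$ and momenta $p^{(i)}$ such that $z_i=z(x_i+\cdot)/m(\xi_i)$ satisfies
$$|z_i|\le W_N\ \text{ for }x\ge-i,\qquad|z_i(0,p^{(i)})|>\tfrac34W_N(p^{(i)}).$$
Integrating (5.2) along characteristics gives $|z_i(0,p)|\le(\frac12+e^{-ci})W_N$ for $p^0\ge R$. So $p^{(i)}$ is bounded. As in Lemma 5.1, a subsequence of $z_i$ converges locally uniformly to a continuous axisymmetric $\hat z\not\equiv0$ with
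$$v_1\partial_x\hat z+(\mathcal R\widetilde M)\hat z=2Q^+(\widetilde M,\hat z)-\widetilde M\,\mathcal R\hat z,\qquad|\hat z|\le W_N,\qquad J(\hat z)=0. \tag{5.3}$$

We next improve the decay in $p$. With $V=\widetilde M^{3/4}$, the identity $V'V'_*=VV_*$ gives
$$\frac{Q^+(\widetilde M,V)}V=\iint w\sigma V_*\widetilde M(p')^{1/4}\,d\omega\,dq.$$
This tends to $0$ as $|p|\to\infty$, since $K'$ is uniform on an interval of length at least $|K-K_*|$. Put $\Phi=V+\varepsilon W_N$ and $A=\sup|\hat z|/\Phi$. From (5.3) and Theorem 3.3(3) we get $|\hat z|\le\frac12A\Phi+CV$ outside a fixed ball. Inside that ball, $|\hat z|\le1\le CV$. Thus $A\le2C$, and letting $\varepsilon\to0$ gives $|\hat z|\le2CV$.

Set $\psi=\hat z/\widetilde M$. The function $B(x)=\int v_1\psi^2\widetilde M\,dp$ is bounded, and
$$\frac{dB}{dx}=-\frac12\iiint w\sigma\widetilde M\widetilde M_*(\psi'+\psi'_*-\psi-\psi_*)^2.$$
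If $B$ is constant, then $\psi(x,\cdot)\in\operatorname{span}\{1,p^0,p_1\}$ for every $x$. In that case $J(\hat z)=0$ and Lemma 3.1(3) force $\psi=0$. This reasoning applies to every limit of translates of $\hat z$ tending to $\pm\infty$, because $B$ is monotone and bounded. Hence $B(\pm\infty)=0$. Therefore $B\equiv0$ and $\hat z\equiv0$, a contradiction. ∎

**Remarks.** (1) We make no claim about uniqueness or stability of the profile.

(2) Massless particles, and cross-sections which vanish or are unbounded, are not covered.

## 6. Examples

Hard balls, for which $\sigma$ is constant, satisfy (H1). So does $\sigma=a(g)b(\vartheta)$ whenever $a$ and $b$ are continuous and lie between positive constants.

Fix any upstream density and temperature. Theorems 5.3 and 5.4 give a profile for every $U_-\in(c_s,1)$. To see how strong these shocks become, let $U_-\to1$. By (7.1), the quantities
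$$\frac Ej=\frac h{\sqrt{1-U^2}},\qquad\frac PE=U+\frac Th\,\frac{1-U^2}U$$
take the same values on both sides. Section 7 shows that $U_+^2<c_s^2\le5/12$. The first identity therefore gives $T_+\to\infty$, and so $T_+/h_+\to\frac14$. Since $P/E\to1$, the second gives $U_+\to\frac13$.

The temperature ratio is thus unbounded. For $U_-$ near $1$ we have $\int M_+^2/M_-\,dp=\infty$, so the two end states do not even lie together in $L^2(M_-^{-1}dp)$, the usual space of perturbation theory.

## 7. Appendix

**Proof of Lemma 3.1.** Let $\mathbb E$ be the mean for the probability proportional to $e^{-p^0/T}dp$, and put $\epsilon=\mathbb E\,p^0=h-T$. Integration by parts gives $\mathbb E[v_1p_1]=T$ and $\mathbb E[p_1^2]=Th$. Since $T^2(c_p-1)$ is the variance of $p^0$, we have $c_p>1$ and
$$T^2c_p=1+5Th-h^2,\qquad T^2c_p'=3Tc_p-h(2c_p-5).$$
If $c_p(T_0)<\frac52$, the second identity gives $c_p'\ge c/T^2$ on $(0,T_0]$, which is incompatible with $c_p>1$. Hence $c_p\ge\frac52$ and $Tc_p'\le3c_p$. Moreover $\epsilon-3T=\mathbb E[1/p^0]\ge1/\epsilon$, so $h>4T$.

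Put $a=1/c_p\le\frac25$, $b=T/h\le\frac14$ and $\Delta=1-a-b$. Then $c_s^2=b/(1-a)\le\frac5{12}$. With $U=\tanh\phi$, an equilibrium has
$$n=\rho\cosh\phi,\qquad j=\rho\sinh\phi,\qquad E=jh\cosh\phi,\qquad P=\rho(h\sinh^2\phi+T). \tag{7.1}$$

(1) Fix $j>0$ and $B=E/j$. The equilibria with these values are parametrized by
$$X=h\sinh\phi=\sqrt{B^2-h^2}\in(0,\sqrt{B^2-1}),$$
and $P/j=\Pi(X):=X+Th/X$. Since $dT/dX=-aX/h$,
$$\Pi'=\Delta-\frac{Th}{X^2}=\Delta-\frac b{\sinh^2\phi},$$
which has the sign of $U-c_s$. At a critical point of $\Pi$,
$$\Delta X\,\Pi''=\Delta+\Delta^2+aT\frac{d(a+b)}{dT}\ge\Delta+\Delta^2-3a^2+ab-b^2.$$
The last expression decreases in both $a$ and $b$ on $[0,\frac25]\times[0,\frac14]$, and equals $\frac3{100}$ at $(\frac25,\frac14)$. So every critical point is a strict minimum, and there is at most one. Since $\Pi\to\infty$ as $X\to0$, part (1) follows.

(2) For a supersonic state, $Th/X^2<\Delta<1$. Using $\epsilon^2\ge1+3T\epsilon$, we obtain
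$$B^2-\Pi^2>h^2-3Th=\epsilon^2-T\epsilon-2T^2\ge1+2T(\epsilon-T)>1.$$

(3) In the rest frame the form equals $\rho\cosh\phi\;\mathbb E[(U+v_1)\psi^2]$. The functions
$$1,\qquad \frac{p_1}{\sqrt{Th}},\qquad \frac{p^0-\epsilon}{T\sqrt{c_p-1}}$$
are orthonormal for $\mathbb E$. In this basis the only nonzero entries of the matrix of $v_1$ couple the second function to the other two. They are $\sqrt b$ and $\sqrt{b/(c_p-1)}$. Hence the matrix of $U+v_1$ has eigenvalues $U$ and $U\pm c_s$. ∎

**Proof of Theorem 3.3.** Let $d\mu=dp/p^0$ be the Lorentz invariant measure. Computing in the centre-of-momentum frame shows that an outcome $p$ of a collision between $a$ and $b$ has, under $d\omega$, the law
$$\frac{\sqrt s}{2\pi g}\,\delta_0\big(\langle p,a\rangle+\langle p,b\rangle-1-\langle a,b\rangle\big)\,d\mu(p),$$
where $\delta_0$ is the Dirac mass. Therefore
$$p^0Q^+(f_1,f_2)(p)=\frac1{4\pi}\iint s\sigma f_1(a)f_2(b)\,\delta_0\big(\langle p,a\rangle+\langle p,b\rangle-1-\langle a,b\rangle\big)\,d\mu(a)\,d\mu(b). \tag{7.2}$$
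We take this surface integral as the value at every $p$.

In the rest frame of $p$, use the energies $\alpha=\langle p,a\rangle$, $\beta=\langle p,b\rangle$ and the directions of $a$ and $b$ as coordinates. On the surface of integration, $s=2(\alpha+\beta)$ and $\sigma$ depends only on $\alpha,\beta$. The cosine of the angle between the two directions is
$$t=\sqrt{\frac{(\alpha-1)(\beta-1)}{(\alpha+1)(\beta+1)}}.$$
Let $f^\alpha$ denote $f$ as a function of direction at energy $\alpha$ in this frame. Let $\mathcal A_t$ average a function on $S^2$ over the circles of angular radius $\arccos t$. Then, with surface measure on $S^2$,
$$p^0Q^+(f_1,f_2)(p)=\int_1^\infty\!\!\int_1^\infty(\alpha+\beta)\,\sigma\;(f_1^\alpha,\mathcal A_tf_2^\beta)_{L^2(S^2)}\,d\alpha\,d\beta. \tag{7.3}$$
The operator $\mathcal A_t$ multiplies spherical harmonics of degree $m$ by the Legendre polynomial $P_m(t)$. These multipliers are bounded by $1$, and they tend to $0$ as $m\to\infty$, uniformly on compact subsets of $(-1,1)$.

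Write $\alpha=\cosh r$ and $p^0=\cosh r_p$. On $\{\langle p,a\rangle=\alpha\}$ we have $a^0\ge\cosh(r-r_p)\ge\alpha/(2p^0)$. Set $\|f\|_*^2=\int(p^0)^3f^2dp$. The Cauchy–Schwarz inequality gives
$$\int_1^\infty\cosh(r-r_p)\,\|f^\alpha\|_2\,d\alpha\le\|f\|_*\Big(\int_{\mathbb R}\frac{dr}{\cosh^2r}\Big)^{1/2}=\sqrt2\,\|f\|_*.$$
Consequently
$$|Q^+(f_1,f_2)|\le8\sigma_1\|f_1\|_*\|f_2\|_*. \tag{7.4}$$
We also use the elementary bound
$$\int\frac{|f(a)|}{|p-a|}\,da\le C\|f\|_\infty^{1/3}\|f\|_1^{2/3}. \tag{7.5}$$

(1) It suffices to prove convergence when the point of evaluation converges as well. Composing with the corresponding boosts preserves weak convergence and domination, so we may evaluate at $p=0$. Up to a uniformly small error, (7.4) lets us restrict (7.3) to bounded $\alpha,\beta$. We may then restrict to harmonics of bounded degree. What remains is the integral of $f_1(a)f_2(b)$ against an $L^1$ kernel, and this passes to the limit.

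(2) Let $f_R=f\,1_{\{p^0\le R\}}$. By (7.4),
$$Q^+(f,f)\le Q^+(f_R,f_R)+CBR^{-1/2}\|f\|_\infty.$$
The first term on the right vanishes unless $p^0\le2R$, and then only $\alpha,\beta\le4R^2$ occur in (7.3). Separating low and high harmonics, we have in this range
$$|(\chi_1,\mathcal A_t\chi_2)|\le\varepsilon\|\chi_1\|_2\|\chi_2\|_2+C_{\varepsilon,R}\|\chi_1\|_1\|\chi_2\|_1.$$
Also
$$\int\|f_R^\alpha\|_1\,d\alpha=\int\frac{f_R(a)\,d\mu(a)}{\sqrt{\langle p,a\rangle^2-1}}\le C_R\int\frac{f(a)}{|p-a|}\,da.$$
With (7.5) this gives $Q^+(f_R,f_R)\le C\varepsilon B\|f\|_\infty+C_{\varepsilon,R,B}\|f\|_\infty^{2/3}$. Taking $R$ large and $\varepsilon$ small, and using Young's inequality, we obtain (2).

(3) and (4). We return to the original frame in (7.2). The integral of $\delta_0$ over the direction of $b$ is at most $2\pi/(|p-a||b|)$. Also $s\le4a^0b^0$ and $b^0\ge p^0-a^0$. So, for $f\ge0$ and any function $\Phi\geq0$ of the energy,
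$$Q^+(f,\Phi)(p)\le\frac{2\sigma_1}{p^0}\int\frac{f(a)}{|p-a|}\int_{\max(1,\,p^0-a^0)}^\infty\xi\,\Phi(\xi)\,d\xi\,da. \tag{7.6}$$
Fix $p$ and write $f=f^\flat+f^\sharp$, where $f^\flat=f\,1_{\{a^0\le p^0/k\}}$. Since $|p-a|\ge p^0-a^0$ and $(1-1/k)^{1-l}\le3$ for $l\le k$, (7.6) gives
$$Q^+(f^\flat,W_l)(p)\le\frac{6\sigma_1n(f)}{l-2}W_l(p). \tag{7.7}$$

For (3), take $k=l$. By (7.5) and (7.6), $Q^+(f^\sharp,W_l)(p)\le C_lB\,W_{l+2}(p)$.

For (4), use
$$Q^+(f,f)\le2Q^+(f^\flat,\Phi)+Q^+\big(f^\sharp,\Phi\,1_{\{b^0>p^0/k\}}\big).$$
The first term is covered by (7.7). By (7.5) and (7.6), the second is at most
$$C_k\,p^0\,\Phi(p^0)\,B^{1/3}\big(k^2B/(p^0)^2\big)^{2/3},$$
which is the required bound. ∎

**Proof of Lemma 3.6.** Put $\psi=f/M$. Multiply (3.6) by $\log(\psi+\varepsilon)$, whose modulus is at most $|\log\varepsilon|+Cp^0$. With
$$H_\varepsilon=\int v_1M\{(\psi+\varepsilon)\log(\psi+\varepsilon)-\psi+1\}\,dp,$$
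the symmetries of the collision measure give
$$\frac{dH_\varepsilon}{dy}=-\frac\lambda{4n}\iiint w\sigma MM_*(\psi'\psi'_*-\psi\psi_*)\log\frac{(\psi'+\varepsilon)(\psi'_*+\varepsilon)}{(\psi+\varepsilon)(\psi_*+\varepsilon)}.$$
Where the integrand is negative, $|\psi'\psi'_*-\psi\psi_*|\le\varepsilon(\psi+\psi_*+\psi'+\psi'_*)$. So its negative part has integral $O(\varepsilon|\log\varepsilon|)$, uniformly in $y$. As $\varepsilon\to0$, $H_\varepsilon\to H$ by dominated convergence, and Fatou's lemma applied to the positive part gives the inequality.

If $H$ is constant and $\lambda>0$, then $D=0$ for almost every $y$. Hence $Q(f,f)=0$ and $\partial_yf=0$. ∎
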